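\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,natbib,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Every Regular Model Is Asymptotically\\ an Exponential Family of the Same Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Neural exponential families are used in Likelihood-Free Inference to approximate the likelihood of a simulator, with as many learned statistics as there are parameters. Such a representation is exact only for special models, and the classical approximations of this size are local. We prove that it is asymptotically exact for every regular model. A model with $p$ parameters merges in total variation, uniformly over compact parameter sets, with a full exponential family that has $p$ sufficient statistics. The natural parameter is a $C^1$ change of coordinates that depends only on the Fisher information. It comes from a geometric theorem of Nash--Kuiper type: every continuous Riemannian metric is a Hessian metric in suitable $C^1$ coordinates. For smooth models we also obtain polynomial convergence rates. Two lower bounds complete the picture. Fewer than $p$ statistics never suffice, and if the natural parameter is a fixed smooth map, a generic model needs at least $(p^2+3p-2)/4$ of them.
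\end{abstract}

\section{Introduction}\label{sec:intro}

Many scientific models can be simulated although their likelihood cannot be evaluated. Likelihood-Free Inference (LFI) approximates the posterior of such a model from simulations, usually after compressing the data into a few statistics. \citet{PD22} proposed to learn these statistics by fitting a conditional exponential family
\[
q(x|\theta)\propto h(x)\exp\{\eta(\theta)^Tf(x)\},
\]
where $\eta$, $f$ and $\log h$ are neural networks. They set the dimension of $f$ equal to the number $p$ of parameters and obtained accurate posteriors, including for time-series models that are not exponential families.

Existing theory does not explain why so small a family should be adequate. By the Pitman--Koopman--Darmois theorem \citep{Koopman36}, exact reduction to a fixed number of statistics is confined to exponential families. Universal approximation \citep{Khemakhem20} lets the dimension of $f$ grow without bound. Local asymptotic normality gives an exponential family with $p$ statistics, but only on neighbourhoods of radius $n^{-1/2}$, where $n$ is the sample size. The classical global approximation is Gaussian with a varying covariance matrix, and it uses $p(p+3)/2$ statistics. There is even a geometric reason to expect that $p$ cannot be enough. The Fisher information of a full exponential family is a Hessian, and for $p\ge3$ a generic metric is not a Hessian in any smooth coordinates \citep{AA14}.

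In this work we show that $p$ statistics are enough for every regular model (Theorem~\ref{th:main}). The approximation holds in total variation on the original sample space, uniformly over the parameter set. It therefore gives the correct posterior for all priors at once. The obstruction above turns out to be a matter of smoothness: every metric is a Hessian in coordinates that are only once differentiable (Theorem~\ref{th:hessian}). We also prove that the number $p$ is optimal (Theorem~\ref{th:low}), and that the loss of smoothness cannot be avoided, since a fixed smooth natural parameter generically needs order $p^2$ statistics (Theorem~\ref{th:smooth}).

Section~\ref{sec:setup} introduces the models and the approximating families. Section~\ref{sec:upper} gives the approximation theorem, its geometric basis and convergence rates, and Section~\ref{sec:lower} gives the lower bounds. Related works are discussed in Section~\ref{sec:related} and open questions in Section~\ref{sec:conclusion}. All proofs are in the appendices.

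\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean or operator norm, and for its supremum when the argument is a function. The $L^1$ norm is $\|\cdot\|_1$. The Jacobian and Hessian are $D$ and $D^2$. The $r$-jet $j^rF(\theta)$ is the vector of all derivatives of $F$ at $\theta$ of order at most $r$. ``Smooth'' means $C^\infty$, and a \emph{metric} is a continuous field of positive definite matrices. The symbol $\tilde O$ hides powers of $\log n$. Throughout, $N=p(p+1)/2$.

\section{Regular models and exponential families}\label{sec:setup}

\subsection{Regular models}
Let $\U\subseteq\R^p$ be open. For each $n$, the data $X\in\X_n$ have law $P_{n,\theta}$, $\theta\in\U$, with a jointly measurable density $p_n(x|\theta)$. Inference takes place on a compact set $\Theta\subset\U$ with non-empty interior. We fix a compact neighbourhood $\Theta'\subset\U$ of $\Theta$.

We are given a metric $g$ on $\U$, the Fisher information, and estimators $T_n:\X_n\to\R^p$. For a parameter value $\theta$, put
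\[
Z=\sqrt n\,(T_n-\theta),\qquad \theta_u=\theta+u/\sqrt n,\qquad \|u\|_\theta^2=u^Tg(\theta)u,\qquad \gamma_\theta(u)=e^{-\|u\|_\theta^2/2}.
\]
The model is \emph{regular} if the following hold under $P_{n,\theta_n}$, with $Z$ centred at $\theta_n$, whenever $\theta_n\to\theta\in\U$ and $u_n\to u\in\R^p$:
\begin{enumerate}[label=\textbf{A\arabic*}]
\item\label{A1} $Z$ converges in distribution to $\mathcal N(0,g(\theta)^{-1})$;
\item\label{A2} $\displaystyle \log\frac{p_n(X|\theta_n+u_n/\sqrt n)}{p_n(X|\theta_n)}-u^Tg(\theta)Z+\tfrac12\|u\|_\theta^2\to0$ in probability.
\end{enumerate}
This is uniform local asymptotic normality together with an efficient estimator. For i.i.d.\ Euclidean observations it holds whenever the parameter is identifiable and the root density is continuously differentiable in $L^2$ with non-singular information \citep[Sections 2.1 and 2.5]{BKRW93}. Our arguments do not otherwise use independence.

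\subsection{Conditional exponential families}
\begin{definition}
An exponential family of \emph{rank} $k$ is a family of densities on $\X_n$ of the form
\[
q(x|\theta)=h(x)\exp\{\eta(\theta)^Tf(x)-A(\theta)\},\qquad\theta\in\Theta,
\]
with measurable $\eta:\Theta\to\R^k$, $f:\X_n\to\R^k$ and $h\ge0$. Its error is $e(\theta)=\|p_n(\cdot|\theta)-q(\cdot|\theta)\|_1$. A sequence of families $q_n$, with errors $e_n$, is \emph{asymptotically exact} if $\sup_\Theta e_n\to0$.
\end{definition}
Given a prior $\pi$ on $\Theta$, we write $\pi_0(\cdot|x)$ for the true posterior and $\pi_q(d\theta|x)\propto\pi(d\theta)\exp\{\eta(\theta)^Tf(x)-A(\theta)\}$ for the approximate one.

\section{Likelihood approximation with $p$ statistics}\label{sec:upper}

\subsection{The approximation theorem}
\begin{theorem}\label{th:main}
Assume \ref{A1} and \ref{A2}. There are $C^1$ diffeomorphisms $\eta$ and $\mu$ of $\R^p$, depending only on $g$ and the parameter set, and base measures $h_n$, such that the families of rank $p$
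\[
q_n(x|\theta)=h_n(x)\exp\{n\,\eta(\theta)^T\mu(T_n(x))-A_n(\theta)\}
\]
satisfy
\[
\sup_{\theta\in\Theta}\|p_n(\cdot|\theta)-q_n(\cdot|\theta)\|_1\longrightarrow0.
\]
\end{theorem}
The set $\eta(\Theta)$ has non-empty interior in $\R^p$, so $q_n$ is part of a full exponential family and is not a curved one. It is classical that $T_n$ is asymptotically sufficient. The new point is that data and parameter interact only through one inner product in $\R^p$, on the whole of $\Theta$.

\begin{corollary}\label{cor:post}
A regular model is asymptotically equivalent on $\Theta$, in Le Cam's sense, to a sequence of natural exponential families on $\R^p$. Moreover, with $X$ drawn from the prior predictive distribution,
\[
\E\|\pi_0(\cdot|X)-\pi_{q_n}(\cdot|X)\|_1\le2\int e_n\,d\pi\longrightarrow0,
\]
uniformly over all priors $\pi$ on $\Theta$.
\end{corollary}
Both results are proved in Appendix~\ref{app:main}.

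\subsection{The Fisher information as a Hessian}
It is convenient to work with periodic metrics. Choose $L$ with $\Theta'\subset(-L/2,L/2)^p$, interpolate between $g$ and the identity outside $\Theta'$ by a smooth cut-off, and extend the result with period $L$ in each coordinate. This preserves smoothness and leaves $g$ unchanged on $\Theta'$. ``Periodic'' always refers to this period.

\begin{theorem}\label{th:hessian}
Let $g$ be a continuous periodic metric on $\R^p$. There are a $C^1$ diffeomorphism $\eta$ of $\R^p$, with $\eta-\mathrm{id}$ periodic, and a $C^2$ function $\psi$ with periodic positive definite Hessian, such that
\[
g(\theta)=D\eta(\theta)^T\,D^2\psi(\eta(\theta))\,D\eta(\theta)\qquad\text{for all }\theta.
\]
\end{theorem}
The proof (Appendix~\ref{app:hessian}) is by convex integration. Rapidly compressing and stretching the coordinates in one direction increases the metric on average by a prescribed rank-one term. It also creates an oscillating term of rank one. That term is, up to a small error, the Hessian of a small function, so it can be absorbed into $\psi$. This is why no extra dimension is needed.

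To pass from Theorem~\ref{th:hessian} to Theorem~\ref{th:main}, we take $\mu=\nabla\psi\circ\eta$ and use the Bregman divergence
\begin{equation}\label{eq:bregman}
B(\theta,t)=\psi(\eta(\theta))-\psi(\eta(t))-\mu(t)^T\big(\eta(\theta)-\eta(t)\big).
\end{equation}
The function $-nB(\theta,T_n)$ has the form of a log-likelihood of rank $p$. Near its maximum it agrees to second order with the true log-likelihood. Lemma~\ref{lem:reduction} in Appendix~\ref{app:reduction} supplies a base measure that turns this local agreement into a bound in total variation.

\subsection{Convergence rates}
We measure the error in \ref{A2} by
\[
\Delta_n(R)=\sup_{\theta\in\Theta,\ \|u\|\le2R}\ \int_{\|Z\|\le R}\big|\gamma_\theta(Z)\,p_n(x|\theta_u)-\gamma_\theta(Z-u)\,p_n(x|\theta)\big|\,dx,
\]
and consider the following quantitative assumption:
\begin{enumerate}[label=\textbf{A3}]
\item\label{A3} $g$ is smooth and, for $R=r\sqrt{\log n}$ with any sufficiently large constant $r$,
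\[
\Delta_n(R)+\sup_{\theta\in\Theta}P_{n,\theta}(\|Z\|>R)=\tilde O(n^{-1/2}).
\]
\end{enumerate}

\begin{lemma}\label{lem:iid}
Let $\U$ be convex and let the observations be i.i.d.\ from an identifiable family of positive densities $p(y|\theta)$, with smooth and positive definite Fisher information. Suppose that $\log p(y|\theta)$ is $C^3$ in $\theta$, that its derivatives of orders one to three are bounded in norm by $M(y)$, and that $\sup_\theta\E_\theta e^{\varepsilon M}<\infty$ for some $\varepsilon>0$. Then \ref{A3} holds for the maximum likelihood estimator over $\Theta'$.
\end{lemma}

\begin{theorem}\label{th:rates}
Assume \ref{A3}.
\begin{enumerate}[label=(\alph*)]
\item There are families of rank $p$, whose natural parameters are smooth diffeomorphisms depending on $n$, with $\sup_\Theta e_n=\tilde O\big(n^{-1/(p^2+p+2)}\big)$.
\item There are families of rank $p$, with piecewise quadratic natural parameters, such that $\int_\Theta e_n(\theta)\,d\theta=\tilde O(n^{-1/3})$.
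\end{enumerate}
\end{theorem}
Part (b) gives an expected posterior error $\tilde O(n^{-1/3})$ in every dimension, for any prior with bounded density. Its construction is elementary: it cuts $\Theta$ into small cells and gives up near their boundaries. The uniform statements do not allow such cuts.

\begin{corollary}\label{cor:KL}
In the setting of Lemma~\ref{lem:iid}, let $\Theta$ be convex and let the prior density be bounded above and away from zero on $\Theta$. The families of Theorem~\ref{th:rates}(a) satisfy
\[
\E\,\mathrm{KL}\big(\pi_0(\cdot|X)\,\|\,\pi_{q_n}(\cdot|X)\big)=\tilde O\big(n^{-1/(p^2+p+2)}\big).
\]
\end{corollary}
These three results are proved in Appendix~\ref{app:rates}.

\begin{remark}[Training by the logarithmic loss]
Suppose that a posterior of rank $p$ has expected loss $\E[-\log\pi_q(\theta|X)]$ within $o(1)$ of the infimum over all such posteriors. By Corollary~\ref{cor:KL} and Pinsker's inequality, it merges with the true posterior in expected total variation.
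\end{remark}

\section{Lower bounds on the number of statistics}\label{sec:lower}

The rank in Theorem~\ref{th:main} cannot be reduced, even for the average error and with arbitrary natural parameters.
\begin{theorem}\label{th:low}
Assume \ref{A1} and \ref{A2}. For every sequence of exponential families of rank $k<p$,
\[
\liminf_{n\to\infty}\int_\Theta e_n(\theta)\,d\theta>0.
\]
\end{theorem}

We next ask what happens if the natural parameter is a fixed smooth map, such as a given network with SoftPlus activations. The statistics and base measures remain arbitrary functions of $n$. In particular, multiplying $\eta$ by $n$, or by any matrix depending on $n$, is allowed, because the factor can be moved into $f_n$.

\begin{theorem}\label{th:smooth}
For every $p\ge3$ there are an integer $r$ and a non-zero polynomial $\Pi$ on the space of $r$-jets of symmetric $p\times p$ matrix fields, with the following property. Assume \ref{A1} and \ref{A2} with $g$ smooth. Suppose that an asymptotically exact sequence of families has rank
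\[
k<\frac{p^2+3p-2}{4}
\]
and has the same smooth natural parameter $\eta$ for all $n$. Then $\Pi(j^rg)=0$ throughout the interior of $\Theta$.
\end{theorem}
Theorems~\ref{th:low} and~\ref{th:smooth} are proved in Appendix~\ref{app:lower}.

The equation $\Pi(j^rg)=0$ fails on an open dense set of smooth metrics. Every smooth metric on $\Theta$ is the Fisher information of an i.i.d.\ model, namely $\mathcal N(w(\theta),I)$ for a smooth isometric embedding $w$ \citep{Nash56}. Thus, for generic models with $p\ge3$, the map $\eta$ of Theorem~\ref{th:main} cannot be smooth. For instance, a smooth natural parameter needs at least $7$ statistics when $p=4$, and at least $32$ when $p=10$.

\begin{remark}[The order $p^2$ is attained]
Apply the proof of Theorem~\ref{th:main} to $B(\theta,t)=\frac12\|\theta-t\|_t^2$. This recovers the classical Gaussian approximation, which is asymptotically exact with the smooth natural parameter $(\theta_i,\theta_i\theta_j)_{i\le j}$ of dimension $p(p+3)/2$.
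\end{remark}

\begin{remark}[An explicit example]\label{rem:example}
Let the observations be centred complex Gaussian vectors in $\mathbb C^3$ with covariance $I+vv^*$, where $\|v\|=1$. The parameter is the line spanned by $v$, in a chart of $\mathbb{CP}^2$, so $p=4$. By unitary invariance, $g$ is a multiple of the Fubini--Study metric, whose first Pontryagin form vanishes nowhere. The Pontryagin forms of a smooth Hessian metric vanish \citep{AA14}. A smooth $\eta$ with $k=p$ would make $g$ Hessian on some ball (Appendix~\ref{app:smooth}, Step 2). This model therefore has an asymptotically exact representation of rank $4$ with a fixed $C^1$ natural parameter, and none with a fixed smooth one.
\end{remark}

\section{Related works}\label{sec:related}

\paragraph{Learned statistics in LFI.}
The question studied here comes from the choice of dimension in \citet{PD22}. \citet{Khemakhem20} prove identifiability and universal approximation for the same class, the latter with unrestricted rank. \citet{LT26} give non-asymptotic guarantees for jointly learned summaries and posteriors, using the Bernstein--von Mises theorem to obtain approximately sufficient statistics. \citet{WS26} study posterior consistency with at least $2p+1$ random features. In these last two works the posterior is a general function of the summary, so the constraint of an inner product does not arise.

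\paragraph{Exponential and Gaussian approximations.}
Local approximation by exponential families goes back to \citet{Wald43} and was developed by Le Cam, who also studied global approximations by heteroscedastic Gaussian families \citep{LeCam85,LeCam86}. Our base measure, a localized mixture of the model, is in the spirit of those arguments. A global Gaussian shift of dimension $p$ is available when a covariance stabilizing transformation exists. This always holds for $p=1$, and in general it requires a flat Fisher metric \citep{Holland73}. To our knowledge, no global approximation of rank $p$ was known for general regular models.

\paragraph{Hessian metrics.}
Whether every metric is dually flat, that is, locally Hessian, was asked by \citet{AN00}. \citet{AA14}, and independently Bryant, showed that the answer is negative for smooth structures when $p\ge3$. The same question arises for mirror descent \citep{GWS21}. Theorem~\ref{th:hessian} gives a positive answer in $C^1$ coordinates. The jet count that ends the proof of Theorem~\ref{th:smooth} extends the one of Amari and Armstrong from $k=p$ to higher rank. The earlier steps of that proof are needed because convergence in total variation gives no control of derivatives.

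\paragraph{Convex integration.}
Removing a metric defect by successive rank-one corrugations is the method of \citet{Nash54} and \citet{Kuiper55}. Our hierarchy of frequencies follows \citet{CDS12}. The use of an auxiliary unknown to absorb oscillations parallels the treatment of the Monge--Amp\`ere equation by \citet{LP17}. Related flexibility theorems exist in symplectic and Lorentzian geometry \citep{DL02,Bou24}. The Nash--Kuiper theorem itself, combined with Lemma~\ref{lem:reduction}, would give a curved family of rank $p+1$. A full family of rank $p$ requires Theorem~\ref{th:hessian}.

\section{Conclusions and extensions}\label{sec:conclusion}

We showed that the smallest rank of an asymptotically exact exponential family equals the number of parameters, for every regular model. With a fixed smooth natural parameter, the smallest rank is generically of order $p^2$. Several questions remain open:
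\begin{itemize}
\item We do not claim that the exponents in Theorem~\ref{th:rates} are optimal. More recent corrugation schemes, such as that of \citet{Inauen26}, may improve them.
\item The generic rank for smooth natural parameters lies between $(p^2+3p-2)/4$ and $p(p+3)/2$. We do not know its exact value.
\item Our results concern what the family can represent. They do not bound the number of simulations needed to learn it, and they do not show that Score Matching finds the representation constructed here.
\end{itemize}

\appendix

\section{Hessian metrics by convex integration}\label{app:hessian}

We construct the inverse $\Phi=\eta^{-1}$. Writing $\Phi^*g=D\Phi^Tg(\Phi)D\Phi$, the equation to solve is $D^2\psi=\Phi^*g$.

A smooth pair $(\Phi,\psi)$ is \emph{admissible} if $\Phi-\mathrm{id}$ and $D^2\psi$ are periodic and $\det D\Phi>0$. Its \emph{defect} is $E=D^2\psi-\Phi^*g$. A $C^1$ map with $\Phi-\mathrm{id}$ periodic and $D\Phi$ invertible is a proper local diffeomorphism of $\R^p$. Hence it is a global diffeomorphism, and by periodicity it is bi-Lipschitz.

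\subsection{Reducing the defect}
\begin{lemma}\label{lem:stage}
Let $g$ be a smooth periodic metric and let $(\Phi,\psi)$ be admissible. Suppose that $\|g\|$, $\|g^{-1}\|$, $\|D\Phi\|$ and $\|(D\Phi)^{-1}\|$ are at most $M$, and that $\|E\|\le\delta$ with $\delta>0$. For all large integers $\lambda$ there is an admissible pair $(\Phi_\lambda,\psi_\lambda)$, with defect $E_\lambda$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\|E_\lambda\|+\|\Phi_\lambda-\Phi\|=O(1/\lambda)$ and $\|D^2\Phi_\lambda\|+\|D^3\psi_\lambda\|=O(\lambda^N)$, with constants that may depend on $g,\Phi,\psi,\delta$;
\item $\|D\Phi_\lambda\|$ and $\|(D\Phi_\lambda)^{-1}\|$ are bounded by a constant depending only on $p,L,M,\delta$;
\item if $\delta\le1$, then $\|D\Phi_\lambda-D\Phi\|\le C\sqrt\delta$, with $C$ depending only on $p,L,M$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Decomposition of the defect.} Let $\xi_1,\dots,\xi_N$ be the vectors $\frac{2\pi}{L}e_i$ and $\frac{2\pi}L(e_i+e_l)$, $i<l$. The matrices $\xi_j\xi_j^T$ form a basis of the symmetric matrices. So $E=\sum_jc_j\xi_j\xi_j^T$ with smooth periodic coefficients satisfying $|c_j|\le C_0\delta$, where $C_0=C_0(p,L)$. Put
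\[
a_j=\sqrt{c_j+2C_0\delta},\qquad\Phi_0=\Phi,\qquad\psi_0(y)=\psi(y)+C_0\delta\sum_j(\xi_j^Ty)^2.
\]
The $a_j$ are smooth, positive and at most $\sqrt{3C_0\delta}$. The pair $(\Phi_0,\psi_0)$ has defect $\sum_ja_j^2\xi_j\xi_j^T$.

We remove these terms one at a time, at frequencies $\lambda_j=\lambda^j$. By induction we construct admissible pairs $(\Phi_j,\psi_j)$ that satisfy the bound in (ii) and
\begin{equation}\label{eq:induction}
E_j=\sum_{l>j}a_l^2\xi_l\xi_l^T+O(1/\lambda),\qquad \|D^{m+1}\Phi_j\|+\|D^{m+2}\psi_j\|=O(\lambda_j^m)\quad\text{for each }m\ge0.
\end{equation}
This is clear for $j=0$.

\emph{One corrugation.} Let $j\ge1$ and write $\xi=\xi_j$, $a=a_j$ and $G=\Phi_{j-1}^*g$. Define
\[
\kappa=\xi^TG^{-1}\xi,\qquad v=G^{-1}\xi/\kappa,\qquad\rho=\frac{a\sqrt\kappa}{\sqrt{2+\kappa a^2}}\in(0,1).
\]
Then $\xi^Tv=1$, $Gv=\xi/\kappa$ and $v^TGv=1/\kappa$. The oscillating profile is
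\[
\beta(y,s)=2\sum_{m\ge1}\rho(y)^m\cos(ms)=\frac{1-\rho^2}{1-2\rho\cos s+\rho^2}-1.
\]
It satisfies
\begin{equation}\label{eq:beta}
1+\beta\ge\frac{1-\rho}{1+\rho},\qquad|\beta|\le\frac{2\rho}{1-\rho}.
\end{equation}
Over a period in $s$, the mean of $\beta$ is $0$ and the mean of $\beta^2$ is $2\rho^2/(1-\rho^2)=\kappa a^2$. Hence there are unique smooth functions $V$ and $W$, $2\pi$-periodic in $s$ with mean zero, such that
\[
\partial_sV=\beta,\qquad\partial_s^2W=\frac{2\beta+\beta^2}{\kappa}-a^2.
\]
They are also periodic in $y$. Set
\begin{align*}
\Phi_j(y)&=\Phi_{j-1}(y)+\lambda_j^{-1}V(y,\lambda_j\xi^Ty)\,D\Phi_{j-1}(y)v(y),\\
\psi_j(y)&=\psi_{j-1}(y)+\lambda_j^{-2}W(y,\lambda_j\xi^Ty).
\end{align*}
Both perturbations are periodic, because $\lambda_j$ is an integer.

\emph{Estimates.} By the inductive bound (ii), $\kappa$, $1/\kappa$, $\|v\|$ and $1/(1-\rho)$ are bounded in terms of $p,L,M,\delta$. The functions $v,\beta,V,W$ depend smoothly on $g(\Phi_{j-1})$, $D\Phi_{j-1}$, $a$ and $s$, and these arguments stay in a fixed compact set. By the chain rule and \eqref{eq:induction}, any derivative of these functions that has order $m$ in $y$ is $O(\lambda_{j-1}^m)$. This gives the derivative bounds in \eqref{eq:induction} for $j$. Since $\lambda_{j-1}/\lambda_j=1/\lambda$, it also gives
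\begin{align}
D\Phi_j&=D\Phi_{j-1}(I+\beta v\xi^T)+O(1/\lambda),\label{eq:DPhi}\\
D^2\psi_j&=D^2\psi_{j-1}+\Big(\frac{2\beta+\beta^2}\kappa-a^2\Big)\xi\xi^T+O(1/\lambda),\notag
\end{align}
with $\beta$ evaluated at $(y,\lambda_j\xi^Ty)$. We have $\det(I+\beta v\xi^T)=1+\beta$. By \eqref{eq:beta}, the new pair is therefore admissible and satisfies (ii) for large $\lambda$. Also $g(\Phi_j)=g(\Phi_{j-1})+O(1/\lambda)$, so
\[
\Phi_j^*g=(I+\beta\xi v^T)\,G\,(I+\beta v\xi^T)+O(1/\lambda)=G+\frac{2\beta+\beta^2}{\kappa}\,\xi\xi^T+O(1/\lambda).
\]
Subtracting yields $E_j=E_{j-1}-a^2\xi\xi^T+O(1/\lambda)$, which completes the induction.

The pair $(\Phi_N,\psi_N)$ satisfies (i) and (ii). If $\delta\le1$, the bounds on $\kappa$, $v$ and $1/(1-\rho)$ can be taken independent of $\delta$. Then \eqref{eq:beta} gives $|\beta|\le C\sqrt\delta$ at every step, and (iii) follows from \eqref{eq:DPhi}.
\end{proof}

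\subsection{Proof of Theorem~\ref{th:hessian}}
Replacing $g$ by another metric $\tilde g$ changes the defect of a pair by at most $\|D\Phi\|^2\|g-\tilde g\|$. The constants in Lemma~\ref{lem:stage}(ii) and (iii) do not involve derivatives of the metric. We may therefore apply the lemma to a smooth periodic $\tilde g$ very close to $g$, and then take $\lambda$ large. This has two consequences for the continuous metric $g$.

First, start from $(\mathrm{id},0)$. We obtain a constant $M\ge2$ and admissible pairs of arbitrarily small defect, for which $\|D\Phi\|$ and $\|(D\Phi)^{-1}\|$ are at most $M/2$. Enlarge $M$ so that $\|g\|,\|g^{-1}\|\le M/2$ too.

Second, take an admissible pair with $\|D\Phi\|,\|(D\Phi)^{-1}\|\le M$ and $\|E\|\le\delta\le1/2$. It can be replaced by an admissible pair with defect at most $\delta/4$, while $\Phi$ moves by at most $C_1\sqrt\delta$ in $C^1$. Here $C_1$ depends only on $p,L,M$.

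Choose $\delta_0\le1/2$ with $2C_1\sqrt{\delta_0}\le1/(2M)$. Take a pair of the first kind with defect at most $\delta_0$, and iterate the second operation with $\delta_i=4^{-i}\delta_0$. The total change of $D\Phi$ is at most $1/(2M)$. So the singular values of $D\Phi$ stay in $[1/M,M]$, and the iteration can be continued indefinitely.

The resulting maps $\Phi^{(i)}$ converge in $C^1$ to a map $\Phi$, with $\Phi-\mathrm{id}$ periodic and $D\Phi$ invertible. The defects tend to zero, so $D^2\psi^{(i)}\to\Phi^*g$ uniformly. After subtracting their affine parts at the origin, the $\psi^{(i)}$ converge locally in $C^2$ to a function $\psi$ with $D^2\psi=\Phi^*g$. Take $\eta=\Phi^{-1}$. \qed

\section{Construction of the approximating families}

\subsection{From a divergence to an exponential family}\label{app:reduction}
\begin{lemma}\label{lem:reduction}
Let $B(\theta,t)=a(\theta)+b(t)-\eta(\theta)^T\mu(t)$, where the four functions are measurable and locally bounded, and $\eta,\mu$ take values in $\R^k$. Suppose that $B(\theta,t)\ge c\|\theta-t\|^2$ for all $\theta\in\Theta$ and $t\in\R^p$, with $c>0$. Let $R\ge1$ satisfy $2R/\sqrt n<\mathrm{dist}(\Theta,\R^p\setminus\Theta')$, and put
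\[
\omega(\theta)=\sup_{\|t-\theta\|\le R/\sqrt n}n\,\big|B(\theta,t)-\tfrac12\|t-\theta\|_\theta^2\big|.
\]
Then there is an exponential family with natural parameter $n\eta$ and statistic $\mu\circ T_n$ such that, for all $\theta\in\Theta$,
\begin{equation}\label{eq:master}
e(\theta)\le C\Big\{R^p\big(\Delta_n(R)+\omega(\theta)+e^{-cR^2}\big)+P_{n,\theta}(\|Z\|>R)\Big\}.
\end{equation}
The constant $C$ depends only on $p$, $c$ and the extreme eigenvalues of $g$.
\end{lemma}

\begin{proof}
Define
\[
m(x)=n^{p/2}\int_{\Theta'}\one\{\|T_n(x)-t\|\le R/\sqrt n\}\,p_n(x|t)\,dt,\qquad\tilde q(x|\theta)=m(x)\,e^{-nB(\theta,T_n(x))}.
\]
The function $m$ is integrable. After normalization, $\tilde q$ is a family of the required form, with base measure $h=m\,e^{-nb(T_n)}$. Fix $\theta\in\Theta$ and substitute $t=\theta_u$:
\[
\tilde q(x|\theta)=e^{-nB(\theta,T_n)}\int\one\{\|Z-u\|\le R,\ \theta_u\in\Theta'\}\,p_n(x|\theta_u)\,du.
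\]
Let $K_\theta=\int_{\|v\|\le R}\gamma_\theta(v)\,dv$. It is bounded above and away from zero. We compare $\tilde q$ with $K_\theta\,p_n$ on two regions.

On $\{\|Z\|\le R\}$, the condition $\|Z-u\|\le R$ implies $\|u\|\le2R$, and hence $\theta_u\in\Theta'$. Moreover $|e^{-nB(\theta,T_n)}-\gamma_\theta(Z)|\le\omega(\theta)$ there. Thus
\[
|\tilde q(x|\theta)-K_\theta\,p_n(x|\theta)|\le\int_{\|u\|\le2R}\Big\{\omega(\theta)\,p_n(x|\theta_u)+\big|\gamma_\theta(Z)p_n(x|\theta_u)-\gamma_\theta(Z-u)p_n(x|\theta)\big|\Big\}du.
\]
The integral of this over $\{\|Z\|\le R\}$ is at most $CR^p(\omega(\theta)+\Delta_n(R))$.

On $\{\|Z\|>R\}$, the condition $\|Z-u\|\le R$ implies $\|Z\|\ge\max(R,\|u\|-R)$. Since $nB\ge c\|Z\|^2$, integrating first in $x$ gives
\[
\int_{\|Z\|>R}\tilde q(x|\theta)\,dx\le\int_{\R^p}e^{-c\max(R,\|u\|-R)^2}du\le CR^pe^{-cR^2}.
\]
The mass of $K_\theta\,p_n$ on this region is $K_\theta P_{n,\theta}(\|Z\|>R)$.

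Hence $\epsilon=\|\tilde q(\cdot|\theta)/K_\theta-p_n(\cdot|\theta)\|_1$ is bounded by the right side of \eqref{eq:master}. The total mass of $\tilde q/K_\theta$ is within $\epsilon$ of one, so normalizing gives $e(\theta)\le2\epsilon$. If $m$ vanishes almost everywhere, then $\epsilon=1$ and the bound is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:post}}\label{app:main}
We first show that $\Delta_n(R)\to0$ for fixed $R$. By compactness, it is enough to consider sequences $\theta_n\to\theta$ and $u_n\to u$. Let $\Lambda_n$ be the likelihood ratio in \ref{A2}, and let $\Lambda_n'=\gamma_{\theta_n}(Z-u_n)/\gamma_{\theta_n}(Z)$. By \ref{A1} and \ref{A2}, $\Lambda_n-\Lambda_n'\to0$ in probability, and $\Lambda_n$ converges in law to a lognormal variable of mean one.

Since $\E\Lambda_n\le1$, it follows that $\E\Lambda_n\to1$ and that $\Lambda_n$ is uniformly integrable. In particular, the alternative is contiguous to $P_{n,\theta_n}$, and its singular part has vanishing mass. On $\{\|Z\|\le R\}$ the variables $\Lambda'_n$ are bounded. So $\E\big[|\Lambda_n-\Lambda_n'|\one\{\|Z\|\le R\}\big]\to0$, which proves the claim.

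Now take $(\eta,\psi)$ from Theorem~\ref{th:hessian} and $\mu=\nabla\psi\circ\eta$. Since $D^2\psi$ is uniformly positive definite, $\mu$ is a $C^1$ diffeomorphism of $\R^p$. The divergence \eqref{eq:bregman} has the form required by Lemma~\ref{lem:reduction}. With $d=\eta(\theta)-\eta(t)$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
B(\theta,t)=\int_0^1(1-s)\,d^TD^2\psi(\eta(t)+sd)\,d\;ds.
\end{equation}
As $\eta$ is bi-Lipschitz, $B\ge c\|\theta-t\|^2$. As $D\eta$ and $D^2\psi$ are uniformly continuous, Theorem~\ref{th:hessian} gives
\[
B(\theta,t)=\tfrac12\|t-\theta\|_\theta^2+o(\|t-\theta\|^2),
\]
uniformly in $\theta$. Hence $\sup_\Theta\omega\to0$ for fixed $R$.

By \eqref{eq:master} and \ref{A1}, for each fixed $R$,
\[
\limsup_n\sup_\Theta e_n\le C\Big\{R^pe^{-cR^2}+\sup_{\theta\in\Theta}\Pr\big(\|\mathcal N(0,g(\theta)^{-1})\|\ge R\big)\Big\}.
\]
The right side tends to zero as $R\to\infty$. Letting $R=R_n\to\infty$ slowly enough proves Theorem~\ref{th:main}.

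For the corollary, the Le Cam distance between $p_n$ and $q_n$ is at most $\sup_\Theta e_n$. By sufficiency, $q_n$ is equivalent to the family of laws of $\mu(T_n)$ under $q_n$, which is a natural exponential family on $\R^p$. Finally, the two joint laws of $(\theta,X)$ are at $L^1$ distance $\int e_n\,d\pi$, and their $X$-marginals are no further apart. The triangle inequality gives the bound on the posteriors. \qed

\subsection{Proofs of the convergence rates}\label{app:rates}

\begin{proof}[Proof of Lemma~\ref{lem:iid}]
Let $\ell_n$ be the log-likelihood and $\bar M$ the sample mean of $M$. Let $t$ range over a compact neighbourhood of $\Theta$ inside the interior of $\Theta'$. By Bernstein's inequality, with $P_{n,t}$-probability $1-O(n^{-2})$ uniformly in $t$,
\[
\bar M\le C,\qquad\|\nabla\ell_n(t)\|+\|D^2\ell_n(t)+ng(t)\|\le C\sqrt{n\log n}.
\]
With the same probability, $T_n$ lies within any prescribed fixed distance of $t$. Indeed, the Kullback--Leibler divergence is bounded below outside that distance, and $\ell_n/n$ is $\bar M$-Lipschitz, so Bernstein's inequality on a finite net applies.

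The third derivatives of $\ell_n$ are at most $n\bar M$. Taylor's formula therefore gives $\|T_n-t\|\le C\sqrt{\log n/n}$ on these events. This proves the tail bound in \ref{A3}. It also shows that, for a suitable $C'$, the event
\[
\mathcal E=\big\{\bar M\le C,\ \nabla\ell_n(T_n)=0,\ \|D^2\ell_n(T_n)+ng(T_n)\|\le C'\sqrt{n\log n}\big\},
\]
which does not depend on $t$, has probability $1-O(n^{-2})$.

On $\mathcal E\cap\{\|Z\|\le R\}$, expansion around $T_n$ gives, for $\|u\|\le2R$,
\[
\ell_n(\theta_u)-\ell_n(T_n)=-\tfrac12\|Z-u\|_\theta^2+O(n^{-1/2}\log^{3/2}n).
\]
Using this at $u$ and at $0$, we see that the integrand of $\Delta_n(R)$ is $\tilde O(n^{-1/2})\,p_n(x|\theta)$ on $\mathcal E$. The complement of $\mathcal E$ contributes $O(n^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rates}]
In both parts, the constant $c$ of Lemma~\ref{lem:reduction} will be independent of $n$. We take $R=r\sqrt{\log n}$, with $r$ so large that \ref{A3} applies and $e^{-cR^2}\le1/n$. Then \eqref{eq:master} reads
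\[
e_n(\theta)=\tilde O\big(\omega(\theta)+n^{-1/2}\big).
\]

(a) Apply Lemma~\ref{lem:stage} once, to $(\mathrm{id},0)$, and put $\eta=\Phi_\lambda^{-1}$ and $\psi=\psi_\lambda$. Uniformly for large $\lambda$, the map $\eta$ is bi-Lipschitz and $D^2\psi$ is bounded and uniformly positive definite. Moreover,
\[
D\eta^TD^2\psi(\eta)D\eta=g+O(1/\lambda),\qquad\|D^2\eta\|+\|D^3\psi\|=O(\lambda^N).
\]
By \eqref{eq:taylor}, the divergence \eqref{eq:bregman} satisfies $c\|\theta-t\|^2\le B\le C\|\theta-t\|^2$, and
\[
\omega(\theta)\le CR^2\big(\lambda^{-1}+\lambda^NR/\sqrt n\big).
\]
Take $\lambda=\lceil n^{1/(2N+2)}\rceil$, and note that $2N+2=p^2+p+2$.

(b) Partition $\R^p$ into cubes of side $\delta=n^{-1/6}$. Let $\Gamma_z$ be the Christoffel symbols of $g$ at $z$, viewed as a symmetric bilinear map. On the cube with centre $z$, define
\[
\eta(z+y)=g(z)^{1/2}\big(y+\tfrac12\Gamma_z(y,y)\big)+Kz.
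\]
The identity $\partial_yg(z)=g(z)\Gamma_z(y,\cdot)+(g(z)\Gamma_z(y,\cdot))^T$ shows that $D\eta^TD\eta=g+O(\delta^2)$ on each cube.

If $\theta$ and $t$ lie in cubes with distinct centres $z$ and $z'$, then
\[
\|\eta(\theta)-\eta(t)\|\ge K\|z-z'\|-C\delta,\qquad\|\theta-t\|\le(1+\sqrt p)\|z-z'\|.
\]
Within a cube, $\eta$ is uniformly bi-Lipschitz for large $n$. So for a large constant $K$, the function $B(\theta,t)=\frac12\|\eta(\theta)-\eta(t)\|^2$ satisfies the hypotheses of Lemma~\ref{lem:reduction} with $k=p$.

If $\theta$ is further than $R/\sqrt n$ from the boundary of its cube, then $\omega(\theta)\le CR^2(\delta^2+R/\sqrt n)$. The remaining points of $\Theta$ have measure $O(R/(\delta\sqrt n))$, and $e_n\le2$ there. Both contributions are $\tilde O(n^{-1/3})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KL}]
Let $Y=\log\{\pi_0(\theta|X)/\pi_{q_n}(\theta|X)\}$, under the true joint law. The inequality $y\le(1+y)(1-e^{-y})$, valid for $y\ge0$, gives for any $H>0$
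\[
\E Y\le\E(Y-H)_+ +(1+H)\,\E(1-e^{-Y})_+.
\]
The last expectation is half the expected $L^1$ distance between the posteriors. It is therefore at most $\sup_\Theta e_n$.

Since $\ell_n$ is $n\bar M$-Lipschitz and $\Theta$ is a convex body, restricting the marginal likelihood to a ball of radius $1/n$ around $\theta$ gives $\pi_0(\theta|X)\le Cn^pe^{\bar M}$. The proof of Lemma~\ref{lem:reduction} shows that $\int\tilde q(x|\theta)\,dx$ is bounded above and away from zero for large $n$. Hence $\pi_{q_n}(\theta|X)\ge c\,e^{-nB(\theta,T_n)}\ge c\,e^{-C\|Z\|^2}$. It follows that
\[
Y\le C+p\log n+\bar M+C\|Z\|^2.
\]
We always have $\|Z\|^2\le Cn$, and $\|Z\|^2\le C\log n$ with probability $1-O(n^{-2})$. Also $\E e^{\varepsilon\bar M}\le C$, by Jensen's inequality. So $\E(Y-H)_+=O(1/n)$ when $H$ is a large multiple of $\log n$.
\end{proof}

\section{Proofs of the lower bounds}\label{app:lower}

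Both proofs use the fact that closeness in total variation forces likelihood ratios to agree.

\begin{lemma}\label{lem:ratio}
Assume \ref{A1} and \ref{A2}, and let $q_n$ have components $\eta_n$, $f_n$ and $A_n$. Let $\theta_n$ be a convergent sequence in $\Theta$, fix $u$, and suppose that $\theta_n'=\theta_n+u/\sqrt n\in\Theta$. If $e_n(\theta_n)+e_n(\theta_n')\to0$, then under $P_{n,\theta_n}$
\[
\big(\eta_n(\theta_n')-\eta_n(\theta_n)\big)^Tf_n(X)-u^Tg(\theta_n)Z-c_n\to0\quad\text{in probability},
\]
where $c_n=A_n(\theta_n')-A_n(\theta_n)-\frac12\|u\|_{\theta_n}^2$.
\end{lemma}
\begin{proof}
For $t\in\{\theta_n,\theta_n'\}$, we have $\E_{\theta_n}\big[|q_n(X|t)-p_n(X|t)|/p_n(X|\theta_n)\big]\le e_n(t)$. The true log-likelihood ratio is tight. So it differs from $\log\{q_n(X|\theta'_n)/q_n(X|\theta_n)\}$ by a quantity that tends to zero in probability. Now apply \ref{A2}.
\end{proof}

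\subsection{Proof of Theorem~\ref{th:low}}
Suppose that $\int_\Theta e_n\to0$ along a subsequence. Let $u_1,\dots,u_p$ be the standard basis, and fix a closed ball in the interior of $\Theta$. Averaging over this ball, we find points $\theta_n$ with
\[
e_n(\theta_n)+\sum_ie_n(\theta_n+u_i/\sqrt n)\to0.
\]
We may assume that $\theta_n\to\theta$.

The $p$ vectors $\eta_n(\theta_n+u_i/\sqrt n)-\eta_n(\theta_n)$ lie in $\R^k$ with $k<p$. So they satisfy a linear relation whose coefficients form a unit vector $w_n\in\R^p$. Combining the conclusions of Lemma~\ref{lem:ratio} with these coefficients eliminates $f_n$. It shows that $w_n^Tg(\theta_n)Z$, minus a constant, tends to zero in probability. This contradicts \ref{A1}. \qed

\subsection{Proof of Theorem~\ref{th:smooth}}\label{app:smooth}
By padding $\eta$ with zeros, we may assume that $k$ is the largest integer below $(p^2+3p-2)/4$. Then
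\begin{equation}\label{eq:count}
k\ge p,\qquad 2k-p+1<N.
\end{equation}
The integer $r$ and the polynomial $\Pi$ are chosen in Step 4 and depend only on $p$. By continuity, it suffices to find a zero of $\Pi(j^rg)$ in each open ball $O\subset\Theta$. We shrink $O$ several times without renaming it.

\paragraph{Step 1: a Markov inequality.}
Let $\mathcal V$ be the finite-dimensional space spanned by the components of $\eta$, the coordinate functions and the constants. We claim that, after shrinking $O$, there are points $u_1,\dots,u_m\in[0,1]^p$ and a constant $C$ such that
\begin{equation}\label{eq:markov}
\tau\sup_{t\in\theta+\tau[0,1]^p}\|\nabla F(t)\|\le C\max_l|F(\theta+\tau u_l)-F(\theta)|
\end{equation}
for all $F\in\mathcal V$, all $\theta\in O$ and all small $\tau>0$.

Let $\mathcal K_s(\theta)=\{F\in\mathcal V:j^sF(\theta)=0\}$, and choose $s$ and $\theta_0\in O$ to minimize its dimension. The dimension is upper semicontinuous, and $\mathcal K_{s+1}\subseteq\mathcal K_s$. So on a ball around $\theta_0$ we have $\mathcal K_s=\mathcal K_{s+1}$, and these spaces form a smooth vector bundle.

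Let $\theta\mapsto F_\theta$ be a smooth section of this bundle. Differentiating $j^sF_\theta(\theta)=0$ and using $F_\theta\in\mathcal K_{s+1}(\theta)$ shows that $\partial F_\theta/\partial\theta_i\in\mathcal K_s(\theta)$. Therefore $\mathcal K_s(\theta)$ does not depend on $\theta$, and its elements vanish on the ball. Consequently, on a smaller closed ball,
\[
\|F\|_{C^{s+1}}\le C\|j^sF(\theta)\|\qquad\text{for all }F\in\mathcal V\text{ and all }\theta\text{ in that ball}.
\]
Shrink $O$ to have closure in the interior of this ball.

Choose the $u_l$ so that no non-zero polynomial of degree at most $s$ vanishes at all of them. To prove \eqref{eq:markov}, we may assume $F(\theta)=0$. Let $Q$ be the Taylor polynomial of degree $s$ of $u\mapsto F(\theta+\tau u)$ at zero. In any fixed norm on polynomials, $\|Q\|\ge c\tau^s\|j^sF(\theta)\|$. The Taylor remainder has $C^1([0,1]^p)$ norm at most $C\tau^{s+1}\|j^sF(\theta)\|\le C\tau\|Q\|$. For small $\tau$, the left side of \eqref{eq:markov} is thus at most $C\|Q\|$, while the maximum on the right is at least $c\|Q\|$. This proves the claim.

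\paragraph{Step 2: approximate solutions of $D\eta^TD\mu=g$.}
Fix $\varepsilon>0$ and put $\tau=n^{-1/2}$. For $\theta\in\tau\Z^p\cap O$, let $\mathcal G_\theta$ be the set of $x$ such that, for every $l$,
\[
\big|(\eta(\theta+\tau u_l)-\eta(\theta))^Tf_n(x)-\tau^{-1}u_l^Tg(\theta)(T_n(x)-\theta)-c_{\theta,l}\big|\le\varepsilon.
\]
Here $c_{\theta,l}$ is the constant from Lemma~\ref{lem:ratio}. By that lemma and compactness, $P_{n,\theta}(\mathcal G_\theta)\to1$ uniformly in $\theta$. By contiguity, the same holds for $P_{n,\theta'}(\mathcal G_\theta)$, for each vertex $\theta'$ of the cell $\theta+\tau[0,1]^p$. By \ref{A1}, $P_{n,\theta'}(\|T_n-\theta'\|\le\varepsilon\tau)$ stays uniformly bounded away from zero.

A lattice point belongs to at most $2^p$ cells. So for large $n$ we can choose, for each vertex $\theta'$, a point $x_{\theta'}$ that satisfies $\|T_n(x_{\theta'})-\theta'\|\le\varepsilon\tau$ and lies in $\mathcal G_\theta$ for every cell containing $\theta'$. Set
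\[
\mu(\theta')=\tau^2f_n(x_{\theta'}),
\]
and extend $\mu$ by multilinear interpolation on the cells. The result is a Lipschitz map.

For a vertex $\theta'$ of the cell based at $\theta$, consider
\[
F(t)=\eta(t)^T\big(f_n(x_{\theta'})-f_n(x_\theta)\big)-\tau^{-2}\,t^Tg(\theta)\big(T_n(x_{\theta'})-T_n(x_\theta)\big).
\]
This function belongs to $\mathcal V$. Since $x_\theta$ and $x_{\theta'}$ both lie in $\mathcal G_\theta$, we have $|F(\theta+\tau u_l)-F(\theta)|\le2\varepsilon$ for all $l$. Then \eqref{eq:markov} gives, for every $t$ in the cell,
\[
D\eta(t)^T\big(\mu(\theta')-\mu(\theta)\big)=g(\theta)(\theta'-\theta)+O(\varepsilon\tau).
\]
Each partial derivative of $\mu$ is a convex combination of difference quotients along parallel edges of the cell. Hence, after shrinking $O$ once more,
\begin{equation}\label{eq:approx}
\|D\eta^TD\mu-g\|\le C\varepsilon\quad\text{almost everywhere on }O,
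\end{equation}
for large $n$. Neither $C$ nor $O$ depends on $\varepsilon$.

Steps 1 and 2 are valid for any rank. If $k=p$, then \eqref{eq:approx} shows that $D\eta$ is invertible on a smaller ball, and that $(D\eta^T)^{-1}g$ is there a uniform limit of Jacobians. It is therefore the Jacobian of a smooth map $\mu$. Locally, $\mu\circ\eta^{-1}$ has a symmetric Jacobian and so is a gradient. Thus $g$ is Hessian, as used in Remark~\ref{rem:example}.

\paragraph{Step 3: solving the equation at the level of jets.}
Fix any $r$. Let $\mathcal L_\theta$ be the linear map that sends $j^{r+1}\mu(\theta)$ to $j^r(D\eta^TD\mu)(\theta)$. It depends smoothly on $\theta$. Shrink $O$ so that its rank is constant. The annihilator of its image is then a smooth vector bundle.

Each smooth section of this bundle defines a linear differential operator $\mathcal D$ with smooth coefficients, such that $\mathcal D(D\eta^TD\mu)=0$ for all smooth $\mu$. The same identity holds in the sense of distributions for Lipschitz $\mu$. Letting $\varepsilon\to0$ in \eqref{eq:approx} gives $\mathcal Dg=0$. So $j^rg(\theta)$ lies in the image of $\mathcal L_\theta$ for every $\theta\in O$.

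Fix such a $\theta$ and translate it to the origin. We obtain polynomial maps $\tilde\eta,\tilde\mu:\R^p\to\R^k$, of degree at most $r+1$, with
\begin{equation}\label{eq:jet}
g(t)=D\tilde\eta(t)^TD\tilde\mu(t)+O(\|t\|^{r+1}).
\end{equation}

\paragraph{Step 4: counting jets.}
Since $g(0)$ is invertible, $D\tilde\eta(0)$ has rank $p$. After permuting the components of both maps, we may assume that the Jacobian $J(t)$ of $(\tilde\eta_1,\dots,\tilde\eta_p)$ is invertible at zero.

Consider the one-form $\alpha=\sum_a\tilde\mu_a\,d\tilde\eta_a$. Its exterior derivative is given by the antisymmetric part of $D\tilde\eta^TD\tilde\mu$, which is $O(\|t\|^{r+1})$ by \eqref{eq:jet}. Thus the homogeneous parts of $\alpha$ of degree at most $r+1$ are closed. It follows that $\alpha=dS+O(\|t\|^{r+2})$ for a polynomial $S$ of degree at most $r+2$. Equivalently,
\[
(\tilde\mu_1,\dots,\tilde\mu_p)^T=(J^T)^{-1}\Big(\nabla S-\sum_{a>p}\tilde\mu_a\nabla\tilde\eta_a\Big)+O(\|t\|^{r+2}).
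\]
Together with \eqref{eq:jet}, this expresses $j^rg(0)$ as a fixed rational function of the coefficients of $\tilde\eta_1,\dots,\tilde\eta_k$, of $S$, and of $\tilde\mu_{p+1},\dots,\tilde\mu_k$. The denominators are powers of $\det J(0)$.

These $2k-p+1$ polynomials have at most $(2k-p+1)\binom{r+2+p}{p}$ coefficients in total. An $r$-jet of a symmetric matrix field has $N\binom{r+p}p$ entries. By \eqref{eq:count}, the second number is larger for some $r=r(p)$. For that $r$, the entries of the rational function are algebraically dependent, so a non-zero polynomial $\Pi$ vanishes on its image. This polynomial depends only on $p$, and $\Pi(j^rg(\theta))=0$. \qed

\end{document}
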